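\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\dK}{d_{\mathrm K}}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\epsilon}
\newcommand{\GGG}{\mathcal G}
\newcommand{\HHH}{\mathcal H}
\newcommand{\RRR}{\mathcal R}
\newcommand{\TTT}{\mathcal T}
\newcommand{\FFF}{\mathcal F}
\newcommand{\UUU}{\mathcal U}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Equilibrium states near rank 1 geodesic flows]{Unique equilibrium states for perturbations of geodesic flows in nonpositive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if a H\"older potential has a pressure gap for the geodesic flow of a closed rank 1 manifold, then it has a unique equilibrium state for every $C^\infty$-nearby flow. This holds in all dimensions, and the perturbation need not preserve any geometric structure. In particular, every metric close to a rank 1 metric has a unique measure of maximal entropy, whether or not it has conjugate points. The result extends to negative and to small positive multiples of the geometric potential. The main step is a power bound for the mass that the equilibrium state gives to neighborhoods of semialgebraic hypersurfaces in large spheres, with an exponent independent of the degree.
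\end{abstract}
\maketitle

\section{Introduction}

We study equilibrium states for flows close to the geodesic flow of a closed rank 1 manifold of nonpositive curvature. If the curvature is negative, all nearby flows are transitive and Anosov, so uniqueness persists. If there are singular geodesics, an arbitrarily small perturbation can create conjugate points, homoclinic tangencies, or sinks. We show that uniqueness persists nevertheless.

Knieper \cite{Kn} proved that a rank 1 geodesic flow has a unique measure of maximal entropy. Burns, Climenhaga, Fisher, and Thompson \cite[Theorem A]{BCFT} proved uniqueness for H\"older potentials and multiples of the geometric potential, assuming that the singular set has less than full pressure. Chen, Kao, and Park \cite{CKP} extended this to manifolds without focal points, and Lima and Poletti \cite{LP} gave a proof by symbolic dynamics. There are further results for classes of manifolds without conjugate points \cite{CKW,Wu,Ma}. All of these theorems assume a condition along every geodesic that excludes conjugate points. The problem of carrying uniqueness beyond such metrics is raised, for some partially hyperbolic examples, in \cite{JPR}.

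Throughout, $M$ is a closed connected $C^\infty$ Riemannian manifold of dimension $n+1\ge2$, with nonpositive curvature and rank 1. We write $N=T^1M$, and $X$ for the generator of the geodesic flow $(f_t)$. The \emph{singular set} $\Sing\subset N$ consists of the vectors whose geodesic has a nonzero orthogonal parallel Jacobi field; rank 1 means that $\Sing\ne N$. A continuous function $\ph$ has the \emph{pressure gap} if $P(\Sing,\ph)<P(\ph)$, where $P$ is topological pressure for $(f_t)$. The \emph{geometric potential} is $\ph^u(v)=-\frac{d}{dt}\big|_{t=0}\log\det(df_t|_{E^u_v})$, where $E^u$ is the unstable horospherical bundle.

Let $Y$ be a $C^\infty$ vector field on $N$, with flow $(f^Y_t)$. For an invariant probability measure $\nu$, let $h_\nu$ be its entropy and $\chi^+(\nu)$ the integral of the sum of its positive Lyapunov exponents. Given $\psi\in C(N)$ and $q\in\RR$, put
\[
P_\nu(\psi,q)=h_\nu+\int\psi\,d\nu-q\chi^+(\nu),\qquad P(Y,\psi,q)=\sup_\nu P_\nu(\psi,q).
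\]
A measure attaining the supremum is an \emph{equilibrium state for $(Y,\psi,q)$}. For $q=0$ this is the usual notion, and we write $P_\nu(\psi)$. For $Y=X$ we have $\chi^+(\nu)=-\int\ph^u\,d\nu$, so we recover the equilibrium states of $\psi+q\ph^u$.

\begin{thmx}\label{t:main}
Let $\ph_0$ be H\"older continuous, let $q_0\le0$, and suppose that $\ph=\ph_0+q_0\ph^u$ has the pressure gap. There are a $C^\infty$ neighborhood $\UUU$ of $X$ and $\eps>0$ with the following property. If $Y\in\UUU$, if $\psi$ is H\"older with $\|\psi-\ph_0\|_{C^0}<\eps$, and if $|q-q_0|<\eps$, then $(Y,\psi,q)$ has a unique equilibrium state $\nu$. It is hyperbolic, with $n$ positive and $n$ negative exponents.

As $(Y,\psi,q)\to(X,\ph_0,q_0)$ in $C^\infty\times C^0\times\RR$, the measure $\nu$ converges to the equilibrium state $\mu$ of $\ph$, and $h_\nu\to h_\mu$, $\chi^+(\nu)\to\chi^+(\mu)$, and $P(Y,\psi,q)\to P(\ph)$.
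\end{thmx}

For these potentials, the case $Y=X$ is the uniqueness theorem of \cite{BCFT}. The pressure gap is necessary, since without it $X$ itself has a nonhyperbolic equilibrium state. The zero potential always has the gap \cite{Kn}, \cite[Theorem B]{BCFT}, which gives the following unconditional result.

\begin{thmx}\label{t:metrics}
For every rank 1 metric of nonpositive curvature on a closed manifold there are $\eps>0$ and a $C^\infty$ neighborhood in the space of all Riemannian metrics such that the geodesic flow of each metric in this neighborhood has exactly one measure maximizing $h_\nu-q\chi^+(\nu)$, for each $|q|<\eps$. In particular it has a unique measure of maximal entropy. These measures are hyperbolic.
\end{thmx}

This extends Knieper's uniqueness theorem and the uniqueness in \cite[Theorem D]{BCFT} to an open set of metrics. If there is a singular closed geodesic, then the neighborhood contains open sets of metrics with conjugate points; see \S\ref{s:examples}. The same conclusion holds for nearby Finsler metrics and for weak magnetic fields.

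The uniqueness in Theorem \ref{t:main} comes from a statement about all measures of nearly maximal free energy. The terms used in it are recalled in \S\ref{s:prelim}.

\begin{thmx}\label{t:lifts}
Let $\ph$ be continuous, with the pressure gap and with the Bowen property on $\GGG(\eta)$ for all $\eta>0$, and let $\mu$ be its equilibrium state. Let $Y_k\to X$ in the $C^\infty$ topology, and let $\nu_k$ be ergodic for $Y_k$ with $\liminf P_{\nu_k}(\ph)\ge P(\ph)$. Then:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item for large $k$, the measure $\nu_k$ has $n$ positive and $n$ negative exponents;
\item the stable and unstable lifts of $\nu_k$ converge to those of $\mu$;
\item if $\nu_k'$ is another such sequence for the same $Y_k$, then $\nu_k$ and $\nu'_k$ are homoclinically related for large $k$.
\end{enumerate}
\end{thmx}

The model for Theorem \ref{t:lifts} is the theorem of Buzzi, Crovisier, and Sarig \cite{BCS} that, for smooth surface diffeomorphisms, convergence of entropy forces convergence of Lyapunov exponents. Zang \cite{Za} and Burguet, Luo, and Yang \cite{BLY} treat three-dimensional flows, and \cite{BLY} includes perturbative estimates for measures with one positive exponent. Our passage from (2) to (3) follows \cite{SPR,Za}. The main novelty here is therefore in the case $\dim M\ge3$. Recently Burguet, Liao, and Tong \cite{BLT} studied entropic continuity of exponents in arbitrary dimension, and obtained stability of maximal measures for a class of diffeomorphisms. Some hypothesis is needed in higher dimensions, because an exponent can drop in a direction that carries no entropy. Our task is to exclude this for every $\mu$ as above, even when its dimension is very small.

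The difficulty is that a passage near $\Sing$ can turn an unstable direction of $Y$ into a stable direction of $X$. An unstable disc is then folded, and the folded part is carried into a thin neighborhood of a few hypersurfaces. We prove that such neighborhoods carry exponentially little weight. Approximating a $C^r$ disc by polynomials costs an amount of entropy of order $1/r$, so it is essential that the exponential rate be independent of the degree. The resulting estimate is in the spirit of the gap between dimensional entropies introduced by Buzzi \cite{Bu09}.

One would like Theorem \ref{t:main} to hold in a fixed $C^r$ topology, and for every $q_0$. Both statements are false.

\begin{thmx}\label{t:sharp}
Let $M$ be an orientable rank 1 surface containing an embedded flat cylinder, foliated by closed geodesics, and a regular closed geodesic disjoint from it.
\begin{enumerate}[label=\textup{(\arabic*)}]
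\item For every integer $r\ge1$ there are a smooth $\ph_0$ with the pressure gap and smooth vector fields $Y_k\to X$ in the $C^r$ topology with $\liminf P(Y_k,\ph_0,0)>P(\ph_0)$.
\item For every $q_0>0$ there are a smooth $\ph_0$ such that $\ph=\ph_0+q_0\ph^u$ has the pressure gap, and $Y_k\to X$ in the $C^\infty$ topology with $\liminf P(Y_k,\ph_0,q_0)>P(\ph)$.
\end{enumerate}
\end{thmx}

These examples contradict the convergence assertion in Theorem \ref{t:main}; we do not decide whether uniqueness fails in them. We also leave open the case $\ph_0=0$ with $q_0>0$ not small, and we do not address equidistribution of closed orbits for $Y$. The flows in (2) have sinks, so the full support proved in \cite{BCFT} does not persist.

In \S\ref{s:prelim} we collect background. In \S\ref{s:nc} we prove the nonconcentration estimate, and in \S\ref{s:pressure} we turn it into a pressure estimate for folded discs. Theorem \ref{t:lifts} is proved in \S\ref{s:lifts}, and Theorems \ref{t:main} and \ref{t:metrics} in \S\ref{s:main}. The examples are in \S\ref{s:examples}.

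\section{Preliminaries}\label{s:prelim}

\subsection{Geometry and Gibbs estimates}
Let $\gamma_v$ be the geodesic determined by $v$, and $\pi\colon N\to M$ the projection. Norms on $TN$ refer to the Sasaki metric, and $\xi^\perp$ is the component of $\xi$ orthogonal to $X$. Distances in $N$ are measured with the equivalent metric $\dK(v,w)=\max_{0\le t\le1}d(\gamma_v(t),\gamma_w(t))$. We write $B_t^Y(v,\eps)$ for the open ball in the metric $\max_{0\le s\le t}\dK(f^Y_sv,f^Y_sw)$, and call a set \emph{$(t,\eps)$-separated} if its points are more than $\eps$ apart in this metric. We omit $Y$ when $Y=X$. Put $\Phi(v,t)=\int_0^t\ph(f_sv)\,ds$.

The horospherical bundles $E^s,E^u$ are continuous, invariant, orthogonal to $X$, and of dimension $n$. Put $E^{cs}=E^s\oplus\RR X$. As in \cite{BCFT}, let $\lambda(v)\ge0$ be the least absolute value of a principal curvature of the stable or unstable horosphere at $v$. This function is continuous, vanishes on $\Sing$, and satisfies $\lambda(-v)=\lambda(v)$. By \cite[Lemma 2.11]{BCFT}, for $t\ge0$,
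\begin{equation}\label{e:rate}
\|df_t|_{E^s_v}\|\le Ce^{-\int_0^t\lambda(f_sv)\,ds},\qquad \|df_{-t}|_{E^u_v}\|\le Ce^{-\int_0^t\lambda(f_{-s}v)\,ds}.
\end{equation}
Let $\GGG(\eta)$ be the set of orbit segments $(v,t)$ such that $\lambda$ has average at least $\eta$ on every initial and every final subsegment. The \emph{Bowen property on $\GGG(\eta)$} means that, for some $\eps>0$, the difference $|\Phi(v,t)-\Phi(w,t)|$ is bounded over $(v,t)\in\GGG(\eta)$ and $w\in B_t(v,\eps)$. It holds for $\ph_0+q_0\ph^u$ whenever $\ph_0$ is H\"older \cite[\S7]{BCFT}.

In \S\S\ref{s:prelim}--\ref{s:main}, $\ph$ satisfies the hypotheses of Theorem \ref{t:lifts}, and $P=P(\ph)$. By \cite[Theorem 3.1 and \S6]{BCFT}, $\ph$ has a unique equilibrium state $\mu$, which is ergodic, hyperbolic, and fully supported, with $\mu(\Sing)=0$. A vector with $\lambda(v)=0$ is forward or backward asymptotic to $\Sing$ \cite[Corollary 3.5]{BCFT}, so by recurrence $\lambda>0$ $\mu$-almost everywhere.

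For every small $\eta>0$ there is $\delta_0>0$ such that each $\rho\in(0,\delta_0]$ admits a constant $Q$ with
\begin{equation}\label{e:gibbs}
Q^{-1}e^{\Phi(v,t)-tP}\le\mu(B_t(v,\rho))\le Qe^{\Phi(v,t)-tP}\quad\text{for all }(v,t)\in\GGG(\eta).
\end{equation}
The lower bound is \cite[Lemma 6.1]{BCFT} for large $t$, and follows from full support for bounded $t$. The upper bound is \cite[Proposition 4.21]{CT} together with the Bowen property. We take $\delta_0$ much smaller than the injectivity radius, so \eqref{e:gibbs} also holds for the lift $\widetilde\mu$ of $\mu$ to the unit tangent bundle of the universal cover $\widetilde M$.

\subsection{Entropy of smooth flows}
Embed $N$ isometrically in a Euclidean space. An \emph{$r$-chart} is a $C^r$ map $\sigma\colon[0,1]^n\to N$ whose derivatives of orders $1,\dots,r$ have norm at most 1. It need not be an immersion. We use Yomdin's theorem in the following form; see \cite{Yo,Gr,Bu97}.

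\begin{thm}\label{t:yomdin}
Let $Y$ be a $C^\infty$ vector field and $\beta>0$. For every large $r$ there are $\eps,C>0$ such that, for every $r$-chart $\sigma$, every $v\in N$ and every integer $L\ge1$, the preimage under $\sigma$ of the closed Bowen ball of order $L$ and radius $\eps$ at $v$ is covered by the images of at most $Ce^{\beta L}$ maps $\theta\colon[0,1]^n\to[0,1]^n$ of class $C^r$ such that $\|d\theta\|\le1$ and $f_L^Y\sigma\theta$ is an $r$-chart.
\end{thm}

By Newhouse \cite{Ne}, $(Y,\nu)\mapsto h_\nu$ is upper semicontinuous for the $C^\infty$ and weak* topologies. So is $(Y,\nu)\mapsto\chi^+(\nu)$, which is the infimum over $j\ge1$ of $\frac1j\int\log\|{\wedge}df^Y_j\|\,d\nu$, with the norm taken on the full exterior algebra.

We also use the formula of Ledrappier and Young \cite[\S7]{LY}. Let $\nu$ be ergodic for a smooth diffeomorphism $g$, let $\nu_x$ be its conditional measures on a partition subordinate to the unstable manifolds, and let $V_j(x,\eps)\subset W^u(x)$ be the Bowen ball of order $j$ for the leaf metric. Then
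\begin{equation}\label{e:LY}
h_\nu(g)=\lim_{\eps\to0}\liminf_{j\to\infty}-\tfrac1j\log\nu_x(V_j(x,\eps))\quad\text{for $\nu$-almost every }x.
\end{equation}

\subsection{Hyperbolic measures}
All our vector fields are close to $X$, and so have no zeros. An ergodic measure $\nu$ is \emph{hyperbolic} if the flow direction gives its only zero exponent. Let $E^u_\nu$ and $E^s_\nu$ be the sums of the Oseledets spaces with positive and negative exponents. The \emph{unstable and stable lifts} $\nu^u,\nu^s$ are the images of $\nu$ under $E^u_\nu,E^s_\nu$; they are invariant measures on the Grassmannian bundle of $TN$. With $J_Y(F)=\frac d{dt}\big|_{t=0}\log|\det df_t^Y|_F|$, we have $\chi^+(\nu)=\int J_Y\,d\nu^u$. By \eqref{e:rate}, $E^{u}_\mu=E^{u}$ and $E^s_\mu=E^s$.

\begin{lem}\label{l:rec}
Let $\nu$ be hyperbolic with $n$ positive exponents. Let $\hat\nu$ be an invariant measure on the bundle of $n$-planes that projects to $\nu$ and is carried by planes transverse to $E^s_\nu\oplus\RR Y$. Then $\hat\nu=\nu^u$.
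\end{lem}
\begin{proof}
By Oseledets' theorem, the distance from $df^Y_tF$ to $E^u_\nu$ tends to zero for $\hat\nu$-almost every $F$. It is bounded and its integral is independent of $t$, so it vanishes almost everywhere.
\end{proof}

Two ergodic hyperbolic measures are \emph{homoclinically related} if there are sets of positive measure for each such that the weak unstable manifold of every point of either set meets the weak stable manifold of every point of the other transversally.

\begin{prop}\label{p:coding}
If $\psi$ is H\"older, then two homoclinically related ergodic equilibrium states for $(Y,\psi,q)$ are equal.
\end{prop}

For $q=0$ this is \cite[Corollary 1.2]{LMN}. The general case follows from the same coding, as in \cite[\S4]{LP}. By \cite{LP,LMN}, both measures lift to one suspension flow over an irreducible countable Markov shift, with a H\"older roof bounded away from $0$ and $\infty$. The projection to $N$ is H\"older, and is finite-to-one on a set that has full measure for all invariant probabilities, so it preserves entropy. The weak unstable space $E^{cu}$ depends H\"older continuously on the point of the suspension. Thus both lifts are equilibrium states for the bounded H\"older function $\psi-qJ_Y(E^{cu})$, and they coincide by \cite{BS}.

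\section{Nonconcentration near hypersurfaces}\label{s:nc}

Fix a small $\eta\in(0,1)$ and the corresponding $\delta_0$ from \eqref{e:gibbs}. In this section constants may depend on $M$, $\ph$, and $\eta$, but not on the point $p$, the rays, or the time $L$ introduced below.

\subsection{Rays and the main estimate}\label{s:rays}
Fix $p\in\widetilde M$. A \emph{ray} is a unit speed geodesic $c\colon[0,\infty)\to\widetilde M$ with $c(0)=p$. The metrics $d_t(c,c')=d(c(t),c'(t))$ increase with $t$, and we denote their open balls by $D_t(c,\rho)$. For $w\in T^1\widetilde M$, let $c_w$ be the ray asymptotic to $\gamma_w$.

Put $b=d(p,\cdot)$, $V=\nabla b$, and $U=\nabla V$. Spheres are at least as curved as horospheres, so there is $\Lambda\ge1$ with
\begin{equation}\label{e:U}
\lambda(V)\le U|_{V^\perp}\le\Lambda\quad\text{on }\{b\ge1\}.
\end{equation}
Choose $\delta>0$, small compared with $\delta_0$ and $\Lambda^{-1}$, with the following property. If two geodesics are $1000\delta$-close throughout a unit time interval, then on that interval their tangent vectors are $\delta_0/10$-close and their values of $\lambda$ differ by at most $\eta$.

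We call $t\ge2$ a \emph{hyperbolic time} for $c$ if $\int_s^t\lambda(\dot c)\ge2\eta(t-s)$ for all $s\in[0,t]$. In that case, for $1\le s\le t$,
\begin{align}
\int_s^t\lambda(\dot c')&\ge\eta(t-s)&&\text{for }c'\in D_t(c,200\delta),\label{e:near}\\
d_s(c',c'')&\le Ce^{-\eta(t-s)}d_t(c',c'')&&\text{for }c',c''\in D_t(c,100\delta).\label{e:contract}
\end{align}
For the second inequality, apply \eqref{e:U} and \eqref{e:near} to the Jacobi fields of the family of rays through the segment from $c'(t)$ to $c''(t)$. The upper bound in \eqref{e:U} gives in the same way
\begin{equation}\label{e:expand}
d_{t+s}(c,c')\le Ce^{\Lambda s}d_t(c,c')\quad\text{if }t\ge2,\ s\ge0,\ d_t(c,c')\le1.
\end{equation}

Let $\HHH(\eta)$ be the set of segments $(v,L)$ such that, for all $\ell\in[0,L]$, the set $\{t:\lambda(f_tv)<\eta\}$ has measure at most $\ell/100$ in each of $[0,\ell]$ and $[L-\ell,L]$. Fix a ray $c_0$ and a large hyperbolic time $L$ for it, and define
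\[
\RRR=\{c\in D_L(c_0,\delta):(\dot c(0),L)\text{ and }(\dot c(L),L)\text{ lie in }\HHH(4\eta)\}.
\]
Let $W$ be the ball of radius $\delta_0/2$ about $\dot c_0(L)$, and let $m$ be the image of $\widetilde\mu|_W$ under $w\mapsto c_w$. Its mass is at most 1.

For $c\in D_L(c_0,100\delta)$, let $\Pi(c)$ be the orthogonal projection of $\exp_{c_0(L)}^{-1}c(L)$ to $\dot c_0(L)^\perp\cong\RR^n$. By \eqref{e:U}, if $\delta$ is small then $\Pi$ is a coordinate system that is $2$-bi-Lipschitz for $d_L$ and whose image contains the ball of radius $50\delta$.

A semialgebraic set has \emph{complexity at most $\Delta$} if it is defined using at most $\Delta$ polynomials of degree at most $\Delta$.

\begin{prop}\label{p:nc}
There are $\alpha>0$ and $L_0$ such that for each $\Delta$ there is $C_\Delta$ with the following property. If $L\ge L_0$, $\rho\ge e^{-L}$, and $Z\subset[-1,1]^n$ is semialgebraic of dimension less than $n$ and complexity at most $\Delta$, then
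\[
m\{c\in\RRR:\dist(\Pi(c),Z)\le\rho\}\le C_\Delta\rho^\alpha.
\]
\end{prop}

The point is that $\alpha$ does not depend on $\Delta$. The proof occupies the rest of this section.

\subsection{A doubling property}

\begin{lem}\label{l:shadow}
For every $\delta'>0$ there are $\rho>0$ and $t_0$ such that, if $t\ge t_0$, $\lambda(\dot c(t))\ge\eta$, and $\dK(w,\dot c(t))<\rho$, then $d_t(c,c_w)<\delta'$.
\end{lem}
\begin{proof}
Suppose not, and take counterexamples $p_j,c_j,t_j,w_j$ with $t_j\to\infty$ and $\rho_j\to0$. After applying deck transformations and passing to a subsequence, $\dot c_j(t_j)$ and $w_j$ converge to a vector $v$ with $\lambda(v)\ge\eta$. Then $p_j\to\gamma_v(-\infty)$ and $\gamma_{w_j}(\infty)\to\gamma_v(\infty)$. Since $\gamma_v$ bounds no flat strip, geodesics whose endpoints converge to those of $\gamma_v$ pass arbitrarily close to $\gamma_v(0)$ \cite[Lemma III.3.1]{Ba}. So the distance from $c_j(t_j)$ to $c_{w_j}$ tends to zero. Both rays start at $p_j$, and hence $d_{t_j}(c_j,c_{w_j})\to0$, a contradiction.
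\end{proof}

\begin{lem}\label{l:double}
For every $\delta'>0$ there is $Q$ such that the following holds for large $L$. If $c\in\RRR$, if $t\in[L,2L]$ is hyperbolic for $c$, and if $c'\in D_t(c,3\delta)$, then $m(D_t(c,9\delta))\le Q\,m(D_t(c',\delta'))$.
\end{lem}
\begin{proof}
Put $v'=\dot c'(L)$. We have $(\dot c(L),t-L)\in\GGG(2\eta)$, and hence $(v',t-L)\in\GGG(\eta)$. Suppose $w\in W$ and $c_w\in D_t(c,9\delta)$. The distance $d(\gamma_w(s),c_w(L+s))$ is nonincreasing, and is at most $\delta_0/2+10\delta$ at $s=0$. Since $c_w\in D_t(c',12\delta)$, we get $w\in B_{t-L}(v',\delta_0)$. Conversely, by Lemma \ref{l:shadow} there is $\rho=\rho(\delta')$ such that every $w\in B_{t-L}(v',\rho)$ lies in $W$ and has $c_w\in D_t(c',\delta')$. These two Bowen balls have comparable measure by \eqref{e:gibbs}.
\end{proof}

\subsection{Derivative estimates}
We regard a function of rays as a function on $\widetilde M\setminus\{p\}$ that is constant along rays. Given such a function $h$ and a ray $c$, put
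\[
A_j(t)=\sup\{|\nabla^jh|(y):y\in B(c(t),\delta)\}.
\]

\begin{lem}\label{l:deriv}
For each $k\ge2$ there is $C_k$ such that the following hold whenever $t$ is hyperbolic for $c$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $c'\in D_t(c,100\delta)$, $s\ge1$, and $2\le j\le k$, then $|\nabla^jb|(c'(s))\le C_k(1+|s-t|)^{C_k}$.
\item If $t+\ell\ge t$ is also hyperbolic for $c$, and $h$ is a smooth function of the rays meeting $B(c(t),\delta)$, then
\[
\sum_{j=1}^kA_j(t+\ell)\le C_ke^{-k\eta\ell}A_k(t)+C_k(1+\ell)^{C_k}\sum_{j=1}^{k-1}A_j(t),
\]
and $|\nabla h|(c(t+\ell))\ge e^{-\Lambda\ell}|\nabla h|(c(t))$.
\end{enumerate}
\end{lem}
\begin{proof}
For a covariant $j$-tensor $S$, let $S^\perp$ be obtained by projecting each argument to $V^\perp$, and let $U\cdot S$ be the sum of the $j$ tensors obtained by applying $U$ to one argument. Let $u=b$ and $j\ge3$, or $u=h$ and $j\ge1$. The function $\langle\nabla b,\nabla u\rangle$ is constant. Differentiating it $j-1$ and $j$ times, and commuting covariant derivatives, gives
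\[
\nabla^ju=(\nabla^ju)^\perp+R_1,\qquad\nabla_V\nabla^ju+U\cdot\nabla^ju=R_2.
\]
For $u=b$, the remainders are bounded by a polynomial in the $|\nabla^ib|$ with $1\le i<j$. For $u=h$, they are bounded by $\sum_{1\le i<j}|\nabla^ih|$ times a polynomial in the $|\nabla^ib|$ with $1\le i\le j+1$. The coefficients depend only on bounds for the curvature tensor and its derivatives. The bundle $V^\perp$ is parallel along rays and is preserved by $U$, so \eqref{e:U} gives, along every ray,
\begin{equation}\label{e:ode}
\frac d{ds}|(\nabla^ju)^\perp|\le-j\lambda\,|(\nabla^ju)^\perp|+|R_2|.
\end{equation}

We prove (a) by induction on $j$. The case $j=2$ is \eqref{e:U}, and all derivatives are bounded at $s=1$ by compactness of $M$. For $1\le s'\le s\le t$, \eqref{e:near} gives
\[
e^{-\int_{s'}^s\lambda(\dot c')}\le\min\{1,e^{\Lambda(t-s)-\eta(t-s')}\}.
\]
The integral in $s'$ of this bound times a power of $1+t-s'$ is at most polynomial in $t-s$. So integrating \eqref{e:ode} proves (a) for $s\le t$. For $s\ge t$, integrate \eqref{e:ode} from $t$ and use $\lambda\ge0$.

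For (b), the flow of $-V$ does not increase distances, since $b$ is convex. Thus a point $c'(s+\ell)$ of $B(c(t+\ell),\delta)$ has $c'(s)\in B(c(t),\delta)$. Also $|s-t|<\delta$ and $c'\in D_{t+\ell}(c,2\delta)$, so $\int_s^{s+\ell}\lambda(\dot c')\ge\eta\ell-2\Lambda\delta$. Induction on $j$, using (a) and \eqref{e:ode}, bounds $|\nabla^jh|$ on $c'([s,s+\ell])$ by a polynomial in $\ell$ times $\sum_{1\le i\le j}A_i(t)$. Use this for $j<k$, and keep the term $-k\lambda$ in \eqref{e:ode} for $j=k$. This gives the first inequality. The second follows from $\nabla_V\nabla h=-U\nabla h$.
\end{proof}

The radial projection to the sphere of radius $L$ is $y\mapsto\exp_y((L-b(y))V(y))$. So by (a), $\Pi$ has uniformly bounded derivatives of every order as a map on $B(c_0(L),10\delta)$.

\subsection{Smooth hypersurfaces}
Fix an integer $k\ge60\Lambda/\eta$. A smooth function $h\colon\RR^n\to\RR$ is \emph{$\ell$-regular} if $|\nabla h|\ge1$ everywhere and its partial derivatives of orders $1,\dots,k$ are bounded by $e^{\ell/2}$. Let $Z_h$ be the set of rays where $h\circ\Pi=0$. We show that $Z_h$ has holes at a definite proportion of scales. The reason is that the gradient cannot decay as fast as the $k$th derivative, so the $k$th derivative can seldom dominate the others.

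\begin{lem}\label{l:holes}
There are $T\ge2$, $\delta'>0$, and $\ell_0$ such that the following holds if $\ell_0\le\ell\le L$ and $h$ is $\ell$-regular. Every $c\in\RRR$ has at least $\ell/(2T)$ hyperbolic times $t\in[L,L+\ell]$, at least $T$ apart, for which $D_t(c,3\delta)\setminus Z_h$ contains a ball $D_t(c',\delta')$.
\end{lem}
\begin{proof}
Apply Lemma \ref{l:deriv} to $h\circ\Pi$, and write $A=A_1+\dots+A_k$. Choose $T\ge2$ such that $C_k(1+s)^{C_k}\le e^s$ for $s\ge T$ and $C_ke^{-k\eta T}\le\frac12e^{-k\eta T/2}$.

The time $L$ is hyperbolic for $c$. So if $t\in[L,L+\ell]$ is not hyperbolic, then $\lambda(\dot c)<4\eta$ on more than half of some interval $[s,t]\subset[L,L+\ell]$. By the Hardy--Littlewood inequality, these $t$ have total measure at most $\ell/25$. By averaging, we can choose $t_0\in[L,L+T)$ such that at most $\ell/(25T)$ of the times $t_i=t_0+iT$, $1\le i<\lfloor\ell/T\rfloor$, fail to be hyperbolic. For large $\ell$, there are then at least $9\ell/(10T)$ indices $i$ for which both $t_i$ and $t_{i+1}$ are hyperbolic. Call such an index \emph{bad} if
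\[
A_k(t_i)>K\sum_{j=1}^{k-1}A_j(t_i),\qquad K=2e^{T+k\eta T/2},
\]
and let $I$ be the number of bad indices.

By Lemma \ref{l:deriv}(b), $A(t_{i+1})\le e^{-k\eta T/2}A(t_i)$ when $i$ is bad, and $A(t')\le e^{t'-t}A(t)$ for any hyperbolic times $t$ and $t'\ge t+T$. Chain these inequalities from $L$ through the hyperbolic $t_i$ to the last one, $t$. This gives
\[
C^{-1}e^{-\Lambda\ell}\le A(t)\le e^{\ell-k\eta TI/2}A(L)\le Ce^{3\ell/2-k\eta TI/2}.
\]
For large $\ell$ we get $I\le6\Lambda\ell/(k\eta T)\le\ell/(10T)$.

Let $t=t_i$ for one of the remaining indices. The interpolation inequality on $B(c(t),\delta)$ gives $\sum_{j=1}^{k-1}A_j(t)\le\frac1{2K}A_k(t)+C'A_0(t)$, with a uniform $C'$ because $M$ is compact. Hence $0<A_1(t)\le2C'A_0(t)$. So $h\circ\Pi$ has no zero in $B(c(t),\delta)$ within distance $1/(4C')$ of a point where its modulus exceeds $A_0(t)/2$. It follows that $B(c(t),\delta)$ contains a ball of fixed radius that is free of zeros. Let $c'$ be the ray through its center. Then $d_t(c,c')<2\delta$, and by \eqref{e:expand} every ray in $D_t(c',\delta')$ meets this ball, for a fixed $\delta'\le\delta$.
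\end{proof}

We pass from holes to measure by a maximal function argument, as in the theory of mean porous sets \cite{KR}.

\begin{lem}\label{l:decay}
There are $\alpha_*>0$ and $\ell_1$ such that, if $\ell_1\le\ell\le L$ and $h$ is $\ell$-regular, then the set $E=\{c\in\RRR:\dist(\Pi(c),h^{-1}(0))\le e^{-2\Lambda\ell}\}$ has $m(E)\le e^{-\alpha_*\ell}$.
\end{lem}
\begin{proof}
By \eqref{e:expand}, $d_{L+\ell}(c,Z_h)<\delta$ for $c\in E$ when $\ell$ is large. Consider the pairs $(c,t)$ with $c\in E$ and $t$ one of the times from Lemma \ref{l:holes}. Select a maximal family of them such that any two selected pairs with $|t_1-t_2|<1$ satisfy $d_{\max(t_1,t_2)}(c_1,c_2)\ge\delta$. This family is finite. To each selected pair attach the ball $D=D_t(c,3\delta)$ and the hole $H_D=D_t(c',\delta'/2)\subset D$. By maximality, each ray of $E$ lies in at least $\ell/(2T)$ of the balls $D$.

The holes have bounded overlap. Indeed, suppose a ray $a$ lies in holes with times $t_1\le t_2$. The ball with time $t_2$ meets $Z_h$, so \eqref{e:contract} gives
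\[
\delta'/2\le d_{t_1}(a,Z_h)\le Ce^{-\eta(t_2-t_1)}.
\]
Thus $t_2-t_1$ is bounded. For the selected pairs $(c,t)$ with $t\in[i,i+1)$ whose balls contain $a$, the points $c(i+1)$ are at least $\delta$ apart and lie within $2+3\delta$ of $a(i+1)$. So their number is bounded too.

Let $g(a)$ be the maximum of $m(E\cap D)/m(D)$ over the balls $D$ of positive measure containing $a$, or zero if there are none. Lemma \ref{l:double} gives $m(D_t(c,9\delta))\le Qm(H_D)\le Qm(D)$. A ball that meets $D$ and has a time at least $t$ is contained in $D_t(c,9\delta)$, because the metrics $d_t$ increase. The Vitali argument, selecting balls in order of increasing time, therefore gives $m\{g>s\}\le Qm(E)/s$. Since $0\le g\le1$ and $m$ has mass at most 1, when $m(E)>0$ we obtain
\begin{align*}
\frac\ell{2T}\,m(E)\le\sum_Dm(E\cap D)&\le Q\sum_D\int_{H_D}g\,dm\\
&\le C\int g\,dm\le C'm(E)\big(1-\log m(E)\big).
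\end{align*}
The lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{p:nc}}
We use the standard facts that closures, boundaries, projections, and smooth cell decompositions of semialgebraic sets have complexity bounded in terms of the original complexity, and that $\dim(\overline S\setminus S)<\dim S$ for nonempty $S$; see \cite{BCR}. The next lemma is a variant of the derivative estimates in the Yomdin--Gromov algebraic lemma \cite{Gr}.

\begin{lem}\label{l:alg}
Given $\Delta$ there is $C$ with the following property. Let $Z\subset[-1,1]^n$ have complexity at most $\Delta$ and dimension at most $j<n$, and let $\tau\in(0,1)$. Then $Z$ is covered by
\begin{itemize}
\item the $C\tau$-neighborhood of a semialgebraic set $Z'\subset[-1,1]^n$ of dimension less than $j$ and complexity at most $C$, and
\item the zero sets of at most $C$ smooth functions $h$ on $\RR^n$ with $|\nabla h|\ge1$, whose derivatives of orders $1,\dots,k$ are bounded by $C\tau^{-nk}$.
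\end{itemize}
\end{lem}
\begin{proof}
For $j=0$, use hyperplanes and $Z'=\emptyset$. Let $j\ge1$. Split the smooth $j$-dimensional part of $Z$ according to the coordinate $j$-plane onto which its tangent space projects with the largest Jacobian, and take cell decompositions over these planes. Up to a set of smaller dimension, which we put in $Z'$, this writes $Z$ as a bounded number of graphs of smooth semialgebraic maps $\zeta\colon\Omega\to\RR^{n-j}$, with $\Omega\subset\RR^j$ open. By Cramer's rule their first partial derivatives are bounded by 1.

Fix one graph and put $K=\tau^{-j}$. Let $\Omega'\subset\Omega$ be the open set where $|\partial^I\zeta_a|<K^{|I|}$ for all components $\zeta_a$ and all $1\le|I|\le k$. Then $\Omega\setminus\Omega'$ is covered by the sets
\[
\{|\partial^I\zeta_a|<K^{|I|},\ |\partial_i\partial^I\zeta_a|\ge K^{|I|+1}\},\qquad1\le|I|<k.
\]
Such a set meets a line in the $i$th direction in a bounded number of intervals, each of length at most $2/K$. So $\Omega\setminus\Omega'$ has volume at most $C\tau^j$.

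Put $\Omega''=\{x:B(x,\tau)\subset\Omega'\}$. By the volume bound, every $x\in\Omega\setminus\Omega''$ is within $C\tau$ of $\partial\Omega\cup\partial\Omega'$. The segment from $x$ to a nearest point of this set stays in $\Omega$ until its endpoint, and $\zeta$ is uniformly Lipschitz along it. Thus $(x,\zeta(x))$ is within $C\tau$ of the part of the closure of the graph lying over $\partial\Omega\cup\partial\Omega'$. This part has dimension less than $j$, and we add it to $Z'$.

Finally, take a cutoff $\omega$ that equals 1 on $\Omega''$, has compact support in $\Omega'$, and satisfies $|\partial^I\omega|\le C\tau^{-|I|}$ for $|I|\le k$. The function $h(x,y)=y_1-\omega(x)\zeta_1(x)$ vanishes on the graph over $\Omega''$ and has the required bounds.
\end{proof}

We now prove Proposition \ref{p:nc} for $\dim Z\le j$, with an exponent $\alpha_j$ independent of $\Delta$, by induction on $j$. Start with the empty set and $\alpha_{-1}=1$. By increasing $C_\Delta$, we may assume that $\rho$ is small in terms of $\Delta$. Define $\ell\le L$ by $\rho=e^{-2\Lambda\ell}$, and apply Lemma \ref{l:alg} with $\tau=e^{-\ell/(4nk)}\ge\rho$. The functions it provides are $\ell$-regular, because $Ce^{\ell/4}\le e^{\ell/2}$. By Lemma \ref{l:decay} and the inductive hypothesis, the measure in question is at most $C(e^{-\alpha_*\ell}+\tau^{\alpha_{j-1}})$, with $C$ depending on $\Delta$. So we can take
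\[
\alpha_j=\min\Big\{\frac{\alpha_*}{2\Lambda},\frac{\alpha_{j-1}}{8\Lambda nk}\Big\},
\]
and $\alpha=\alpha_{n-1}$. \qed

\section{Pressure estimates}\label{s:pressure}

Let $\Gr$ be the compact space of linear subspaces $F\subset T_vN$, $v\in N$, with $\dim F\le n$. Write $v_F$ for the footpoint. We say that $F$ is \emph{tangent to the chart $\sigma$ at $z$} if $v_F=\sigma(z)$ and $F$ contains the image of $d\sigma(z)$. For $\Psi\colon\Gr\to\RR$, define
\[
\Xi^Y_r(\Psi,\eps,t)=\sup\sum_ie^{\Psi(F_i)},
\]
where the supremum is over finite families of subspaces tangent to a single $r$-chart, whose footpoints are distinct and $(t,\eps)$-separated for $Y$. This quantity is nonincreasing in $r$.

\subsection{General estimates}
A bound for $\Xi$ at one large time controls the entropy of all nearby flows.

\begin{lem}\label{l:entropy}
Given $Y$, $\beta>0$, and $r_0$, there are $r\ge r_0$ and $\eps>0$ such that for every large integer $L$ there is a $C^\infty$ neighborhood $\UUU$ of $Y$ with the following property. Suppose $\Psi$ is a bounded Borel function with $\Xi_r^Y(\Psi,\eps,L)\le1$, and let $Y'\in\UUU$. Put $\Psi_j=\sum_{i=0}^{j-1}\Psi\circ df^{Y'}_{iL}$.
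\begin{enumerate}[label=\textup{(\alph*)}]
\item For each $\eps'>0$ there is $C$ with $\Xi_r^{Y'}(\Psi_j,\eps',jL)\le Ce^{\beta jL}$ for all $j\ge1$.
\item If $\nu$ is ergodic for $Y'$ and has at most $n$ positive exponents, then
\[
Lh_\nu+\int\Psi\,d\nu^u\le\beta L.
\]
\end{enumerate}
\end{lem}
\begin{proof}
Take $r,\eps$ from Theorem \ref{t:yomdin} with $\beta/2$ in place of $\beta$. Given an $r$-chart $\sigma$, choose a tangent subspace $F_1$ at which $\Psi$ is within 1 of its supremum over all tangent subspaces. Discard those whose footpoints lie in the closed Bowen ball of order $L$ and radius $\eps$ at $v_{F_1}$, and repeat. The process stops, and $\sum e^{\Psi(F_i)}\le1$. Apply Theorem \ref{t:yomdin} to the $i$th ball, and give each resulting map $\theta$ the weight $w(\theta)=\Psi(F_i)+1$.

Put $g=f_L^{Y'}$. If $Y'$ is close to $Y$, then $g\circ f^Y_{-L}$ is $C^r$-close to the identity. After dividing the cube into a number of subcubes independent of $L$, we may therefore assume that every $g\sigma\theta$ is an $r$-chart. For large $L$ we have $\sum_\theta e^{w(\theta)}\le e^{\beta L}$. Whenever $F$ is tangent to $\sigma$ at $z$, there are $\theta$ and $z'$ with $\theta(z')=z$ and $\Psi(F)\le w(\theta)$, and then $dg(F)$ is tangent to $g\sigma\theta$ at $z'$.

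Iterate this $j$ times. We obtain compositions $\Theta=\theta_1\cdots\theta_j$, with weights $w(\Theta)=\sum w(\theta_i)$, such that:
\begin{itemize}
\item $\sum_\Theta e^{w(\Theta)}\le e^{\beta jL}$;
\item $\|d(g^i\sigma\Theta)\|\le1$ for $0\le i\le j$;
\item if $F$ is tangent to $\sigma$ at $z$, then $z$ lies in the image of some $\Theta$ with $\Psi_j(F)\le w(\Theta)$.
\end{itemize}
By the second property, the image of $\sigma\Theta$ contains a bounded number of $(jL,\eps')$-separated points. This proves (a).

For (b), suppose first that $\nu$ has no positive exponent. Then $h_\nu=0$, and constant charts show that $\Psi\le0$. Otherwise, it suffices to prove the inequality for the ergodic components of $\nu$ under $g$, which have entropy $Lh_\nu$. So assume $\nu$ is ergodic for $g$, and fix $s>0$. By \eqref{e:LY} and the ergodic theorem, there are a point $x$, a number $\eps'>0$, an $r$-chart $\sigma$ with values in a local unstable manifold in $W^u(x)$, and a subset $S$ of its image with $\nu_x(S)>0$, such that for all large $j$ and all $y\in S$,
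\[
\nu_x(V_j(y,\eps'))\le e^{-j(Lh_\nu-s)},\qquad\Psi_j(E^u_\nu(y))\ge j\Big(\int\Psi\,d\nu^u-s\Big).
\]
The spaces $E^u_\nu(y)$ are tangent to $\sigma$. Hence $S$ is covered by the images of at most $\exp j(\beta L-\int\Psi\,d\nu^u+s)$ maps $\sigma\Theta$. The part of $S$ in each image is covered by a bounded number of sets $V_j(y,\eps')$ with $y\in S$. Letting $j\to\infty$ and then $s\to0$ proves (b).
\end{proof}

\subsection{Pressure estimates for folded discs}
Fix $\eta$ as in \S\ref{s:nc}. Let $\TTT_L$ be the interior of the set of $v$ for which $(v,L)$ and $(f_Lv,L)$ lie in $\HHH(5\eta)$. It contains the corresponding set for $6\eta$, so four applications of the maximal ergodic inequality give
\begin{equation}\label{e:typical}
\mu(\TTT_L)\ge1-400\,\mu\{\lambda<6\eta\}.
\end{equation}
Call $F\in\Gr$ \emph{folded} if $v_F\in\TTT_L$ and either $\dim F<n$, or $F$ contains a vector $\xi$ with
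\begin{equation}\label{e:folded}
\|(df_L\xi)^\perp\|<e^{-\eta L}\|\xi\|.
\end{equation}
The folded subspaces form an open set $\FFF_L\subset\Gr$.

\begin{prop}\label{p:fold}
There are $\kappa>0$ and $r_0$ such that for every $\eps>0$ the following holds for all large integers $L$. If $E$ is a $(2L,\eps)$-separated set of footpoints of folded subspaces tangent to an $r_0$-chart $\sigma$, then
\[
\sum_{v\in E}e^{\Phi(v,2L)}\le e^{2LP-\kappa L}.
\]
\end{prop}
\begin{proof}
Put $\beta=\alpha\eta/(10n)$, with $\alpha$ from Proposition \ref{p:nc}. Choose $r_0$ such that Theorem \ref{t:yomdin} applies to $X$ and $\beta$, and $n\eta/(r_0-1)\le\beta$. Let $\eps_1<\eps/2$ be small; all the requirements on it below are independent of $L$.

\emph{Step one: reduction to a measure estimate.}
Take a maximal $(L,\eps_1)$-separated subset $E_1$ of $E$. For $x\in E_1$, let $E_x$ be the part of $E$ in the closed Bowen ball of order $L$ and radius $\eps_1$ at $x$. For small $\eps_1$ and large $L$,
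\begin{equation}\label{e:first}
\sum_{x\in E_1}e^{\Phi(x,L)}\le e^{(P+\beta)L},\qquad\Phi(v,L)\le\Phi(x,L)+\beta L\quad(v\in E_x).
\end{equation}
Fix $x$, and lift it together with $E_x$ to $T^1\widetilde M$. Use the notation of \S\ref{s:rays} with $p=\gamma_x(0)$ and $c_0=\gamma_x$. The balls $B_L(f_Lv,\eps_1)$, $v\in E_x$, are disjoint and lie in $W$. Let $\RRR_x$ be the set of rays $c_w$ with $w$ in one of these balls. By \eqref{e:gibbs},
\begin{equation}\label{e:second}
\sum_{v\in E_x}e^{\Phi(f_Lv,L)}\le Qe^{LP}m(\RRR_x).
\end{equation}

\emph{Step two: locating the rays.}
Let $v\in E_x$ and $w\in B_L(f_Lv,\eps_1)$. The ray $c_v$ stays within $\eps_1$ of $\gamma_v$. So $2L$ is hyperbolic for $c_v$, and $\dK(f_Lw,\dot c_v(2L))\le2\eps_1$. Lemma \ref{l:shadow} gives $d_{2L}(c_v,c_w)<\delta/2$. It follows that $c_w\in\RRR$ and, by \eqref{e:contract}, that $d_L(c_v,c_w)\le Ce^{-\eta L}$.

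Extend $c_v$ to a complete geodesic. For some $|s|\le\eps_1$, the vector $\dot c_v(s)$ is on the stable leaf of $v$, at leaf distance at most $C\eps_1$. Since $(v,L)\in\GGG(2\eta)$, a small stable leaf at $v$ contracts by $e^{-\eta L}$ in time $L$ \cite[Corollary 3.11]{BCFT}. So $\dK(f_Lv,\dot c_v(L+s))\le Ce^{-\eta L}$. As $\Pi$ and $V$ are uniformly Lipschitz near $c_0(L)$, we conclude that
\begin{equation}\label{e:locate}
|\Pi(c_w)-\Pi(\gamma_v(L))|\le Ce^{-\eta L},\qquad|f_Lv-V(\gamma_v(L))|\le Ce^{-\eta L}.
\end{equation}

\emph{Step three: nearly critical values.}
Here we argue as in Yomdin's quantitative Sard theorem \cite{Yo83}. Cover $\sigma^{-1}(E_x)$ by $Ce^{\beta L}$ maps $\theta$ from Theorem \ref{t:yomdin}. After a bounded subdivision, and after discarding the maps that miss $\sigma^{-1}(E_x)$, each $f_L\sigma\theta$ has a lift with image within $2\delta$ of $f_Lx$. The maps
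\[
g=\Pi\circ\pi\circ f_L\circ\sigma\circ\theta\colon[0,1]^n\to[-\tfrac12,\tfrac12]^n
\]
then have uniformly bounded $C^{r_0}$ norm.

For $v\in E_x$, choose $\theta$ and $z$ such that a folded subspace $F$ at $v$ is tangent to $\sigma\theta$ at $z$. Either $d(\sigma\theta)(z)$ has a kernel, or it is an isomorphism onto $F$. In both cases there is a unit vector $u$ for which $d(f_L\sigma\theta)u$ is within $e^{-\eta L}$ of a multiple of $X$ of norm at most 1. Now $d\pi(X(f_Lv))=f_Lv$ and $d\Pi(V)=0$. So \eqref{e:locate} gives $|dg(z)u|\le Ce^{-\eta L}$, and hence $|\det dg(z)|\le Ce^{-\eta L}$.

Divide $[0,1]^n$ into at most $Ce^{\beta L}$ cubes of side at most $e^{-\eta L/(r_0-1)}$. On each cube, $g$ is $Ce^{-\eta L}$-close in $C^1$ to a Taylor polynomial $\bar g$ of degree $r_0-1$. Let $S$ be the image under $\bar g$ of the part of the cube where $|\det d\bar g|\le C'e^{-\eta L}$, with $C'$ large enough to include all the points $z$ above that lie in the cube. Then $S\subset[-1,1]^n$ is a compact semialgebraic set of volume at most $C'e^{-\eta L}$. So every point of $S$ is within $Ce^{-\eta L/n}$ of $\partial S$. The set $\partial S$ has dimension less than $n$, and complexity bounded in terms of $n$ and $r_0$.

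By \eqref{e:locate}, $\Pi(\RRR_x)$ lies in the $Ce^{-\eta L/n}$-neighborhoods of at most $Ce^{2\beta L}$ such sets. Proposition \ref{p:nc} gives
\[
m(\RRR_x)\le Ce^{2\beta L}e^{-\alpha\eta L/n}=Ce^{-8\beta L}.
\]
Together with \eqref{e:first} and \eqref{e:second}, this proves the proposition with $\kappa=5\beta$.
\end{proof}

We now combine the two estimates. Given $\beta>0$, take $r\ge r_0$ and $\eps$ from Lemma \ref{l:entropy} for $X$, and put
\begin{equation}\label{e:Psi}
\Psi(F)=\Phi(v_F,2L)-2L(P+2\beta)+\kappa L\,\mathbf 1_{\FFF_L}(F).
\end{equation}
For large $L$, the definition of pressure and Proposition \ref{p:fold} give
\[
\Xi_r^X(\Psi,\eps,2L)\le e^{-2\beta L}+e^{-4\beta L}\le1.
\]
Fix such an $L$. If $Y$ is close enough to $X$, then every $Y$-invariant measure $\nu$ satisfies
\begin{equation}\label{e:average}
\Big|\frac1{2L}\int\Phi(v,2L)\,d\nu(v)-\int\ph\,d\nu\Big|\le\beta.
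\end{equation}
Apply Lemma \ref{l:entropy}(b) at time $2L$. For $Y$ close enough to $X$, every ergodic $\nu$ with at most $n$ positive exponents satisfies
\begin{equation}\label{e:key}
P_\nu(\ph)+\frac\kappa2\,\nu^u(\FFF_L)\le P+4\beta.
\end{equation}
The order of the choices is: first $\eta$, which determines $\kappa$; then $\beta$; then $L$; and last the neighborhood of $X$.

\section{Proof of Theorem \ref{t:lifts}}\label{s:lifts}

By upper semicontinuity of entropy, every limit of $\nu_k$ is an equilibrium state for $X$ and $\ph$. Thus $\nu_k\to\mu$ and $h_{\nu_k}\to h_\mu$.

\subsection{Convergence of the lifts}
Suppose that along a subsequence $\nu_k$ has at most $n$ positive exponents, and that $\nu_k^u\to\hat\mu$. Then $\hat\mu$ is invariant under $df_t$ and projects to $\mu$. Let $\mathcal B$ be the set of $F\in\Gr$ with $\dim F<n$ or $F\cap E^{cs}\ne0$. For $v\in\TTT_L$ and $\xi\in E^{cs}_v$, \eqref{e:rate} gives
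\begin{equation}\label{e:cs}
\|(df_L\xi)^\perp\|\le Ce^{-4\eta L}\|\xi\|.
\end{equation}
So for large $L$, every element of $\mathcal B$ over $\TTT_L$ is folded. As $\FFF_L$ is open, \eqref{e:key} gives $\hat\mu(\FFF_L)\le8\beta/\kappa$. With \eqref{e:typical} we obtain
\[
\hat\mu(\mathcal B)\le8\beta/\kappa+400\,\mu\{\lambda<6\eta\}.
\]
Let $\beta\to0$ and then $\eta\to0$. We get $\hat\mu(\mathcal B)=0$, and Lemma \ref{l:rec} gives $\hat\mu=\mu^u$.

In particular no subsequence has fewer than $n$ positive exponents. The flip $\iota(v)=-v$ sends $X$ to $-X$ and preserves $\lambda$ and $\Sing$, so $\ph\circ\iota$ satisfies the same hypotheses as $\ph$. Applying the argument to $-\iota_*Y_k$ and $\iota_*\nu_k$ shows that $\nu_k$ also has at least $n$ negative exponents for large $k$. Since $\dim N=2n+1$ and the flow direction has exponent zero, this proves (1). The argument above now applies to every subsequence, in both time directions, and gives (2).

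\subsection{The homoclinic relation}
Put $\chi=\frac12\int\lambda\,d\mu>0$, and fix $a>\chi$ with $\|df_t^{Y_k}\|\le e^{a|t|}$ for all $k$ and $t$. Let $\eps>0$ be small compared with $\chi/a$. By \eqref{e:rate} and the ergodic theorem, there are $T,\vartheta>0$ such that the following open conditions hold on a set of $\mu$-measure greater than $1-\eps/10$:
\[
\|df_T|_{E^s}\|<e^{-\chi T},\qquad\|df_{-T}|_{E^u}\|<e^{-\chi T},
\]
and each of $E^s,E^u,\RR X$ makes an angle greater than $\vartheta$ with the sum of the other two.

Put $g_k=f_T^{Y_k}$. Let $O_k$ be the set where these conditions hold for $g_k$ and $E^s_{\nu_k},E^u_{\nu_k},\RR Y_k$, and where $E^s_{\nu_k},E^u_{\nu_k}$ are within $\omega_k$ of $E^s,E^u$. By (2) and continuity of $E^s,E^u$, we can choose $\omega_k\to0$ so that $\nu_k(O_k)>1-\eps/10$ for large $k$. The maximal ergodic inequality gives a set $K_k\subset O_k$ with $\nu_k(K_k)\ge4/5$ such that every finite forward or backward $g_k$-orbit segment starting in $K_k$ spends at most a proportion $\eps$ of its time outside $O_k$. Therefore, for $x\in K_k$, $i\in\mathbb Z$, and $j\ge0$,
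\[
\|dg_k^j|_{E^s_{\nu_k}(g_k^ix)}\|,\ \|dg_k^{-j}|_{E^u_{\nu_k}(g_k^ix)}\|\le C_0e^{-\chi Tj+C_1aT\eps(|i|+j)}.
\]
The angles at $g_k^ix$ are at least $C_0^{-1}e^{-C_1aT\eps|i|}$, because the orbit visits $O_k$ within $\eps|i|+1$ steps of time $i$. Here $C_0$ is independent of $k$, and $C_1$ is absolute.

Thus the $K_k$ are Pesin blocks with constants independent of $k$. The maps $g_k^{\pm1}$ are bounded in $C^2$. By the stable manifold theorem \cite{BP}, the points of $K_k$ have local stable and unstable manifolds of uniform size, whose tangent spaces have a uniform modulus of continuity. The same holds for the local weak manifolds.

Construct $K'_k$ in the same way for $\nu_k'$. After removing null sets, we may assume that $K_k$ lies in the support of $\nu_k|_{K_k}$, and likewise for $K_k'$. Suppose (3) fails along a subsequence. Pass to a further subsequence on which $\overline{K_k}$ and $\overline{K_k'}$ converge in the Hausdorff metric. Both limits have $\mu$-measure at least $4/5$, so they share a point $v$, and $E^s_v\oplus\RR X(v)\oplus E^u_v=T_vN$. Take a small neighborhood of $v$. For large $k$ it meets $K_k$ and $K_k'$ in sets of positive measure. At points of these sets, the local weak manifolds contain discs of a fixed size that are nearly tangent to $E^s_v\oplus\RR X(v)$ and $E^u_v\oplus\RR X(v)$. So each weak stable disc meets each weak unstable disc transversally. Hence $\nu_k$ and $\nu_k'$ are homoclinically related, a contradiction. \qed

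\section{Proof of Theorems \ref{t:main} and \ref{t:metrics}}\label{s:main}

Now $\ph=\ph_0+q_0\ph^u$ is as in Theorem \ref{t:main}.

\subsection{Uniqueness and convergence}

\begin{lem}\label{l:lsc}
We have $\liminf P(Y,\psi,q)\ge P$ as $(Y,\psi,q)\to(X,\ph_0,q_0)$.
\end{lem}
\begin{proof}
Fix $\beta>0$ and a small $\eta>0$. For large $t$, the vectors with $\lambda(v)\ge\eta$, $\lambda(f_tv)\ge\eta$, and $\Phi(v,t)\ge t(\int\ph\,d\mu-\beta)$ have $\mu$-measure at least $1/2$. By Katok's entropy formula, there is $\eps>0$ such that for large $t$ they include a $(t,\eps)$-separated set with at least $e^{t(h_\mu-\beta)}$ elements. By the specification theorem \cite[Theorem 4.1]{BCFT}, for each $\rho>0$ there is $T$, independent of $t$, such that any sequence of these segments can be $\rho$-shadowed with all transition times equal to $T$.

Let $K$ be the closure of the union of the orbits that shadow bi-infinite sequences in this way. If $\rho$ is small and then $t$ is large, we have $P(K,\ph)\ge P-4\beta$. Every orbit in $K$ visits $\{\lambda\ge\eta/2\}$ with bounded gaps, so $K$ is uniformly hyperbolic by \eqref{e:rate}. By structural stability of hyperbolic sets \cite{FH}, a nearby $Y$ has a hyperbolic set orbit equivalent to $K$. As $Y\to X$, the equivalence tends to the identity, the time change tends to 1, and the hyperbolic splittings converge. Transport an equilibrium state for $\ph|_K$ to this set. Its entropy, its integral of $\psi$, and its value of $\chi^+$ all converge, so $\liminf P(Y,\psi,q)\ge P-4\beta$.
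\end{proof}

Let $(Y_k,\psi_k,q_k)\to(X,\ph_0,q_0)$, and let $\nu_k$ be an ergodic equilibrium state for the $k$th triple. By Lemma \ref{l:lsc}, $\liminf P_{\nu_k}(\ph_0,q_0)\ge P$. We have
\[
P_{\nu_k}(\ph)-P_{\nu_k}(\ph_0,q_0)=q_0\Big(\chi^+(\nu_k)+\int\ph^u\,d\nu_k\Big).
\]
The expression in parentheses vanishes on $X$-invariant measures, so by upper semicontinuity its upper limit is at most zero. Since $q_0\le0$, Theorem \ref{t:lifts} applies to $\nu_k$. It gives $\nu_k\to\mu$, $h_{\nu_k}\to h_\mu$, and $\chi^+(\nu_k)=\int J_{Y_k}\,d\nu_k^u\to\chi^+(\mu)$.

The sequences were arbitrary. So for all triples in some neighborhood of $(X,\ph_0,q_0)$, the ergodic equilibrium states have $n$ positive and $n$ negative exponents and are pairwise homoclinically related. By Proposition \ref{p:coding} there is at most one of them when $\psi$ is H\"older. Almost every ergodic component of an equilibrium state is again one, so only existence remains to be proved.

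\subsection{Existence}
For $q\le0$, the function $\nu\mapsto P_\nu(\psi,q)$ is upper semicontinuous and attains its maximum. We may therefore assume that $q_0=0<q$, so $\ph=\ph_0$.

Fix $\eta$ such that the right side of \eqref{e:typical} exceeds $3/4$. Put $\beta=\kappa/100$, and fix $r$, a large $L$, and $\Psi$ as in \eqref{e:Psi}. We claim that there are $\eps_1\in(0,\kappa/10)$ and a neighborhood of $X$ such that, for $Y$ in this neighborhood, ergodic measures with $P_\nu(\ph)>P-\eps_1$ have $n$ positive and $n$ negative exponents, and every ergodic measure $e$ on the bundle of $n$-planes, with projection $\nu_e$, satisfies one of the following:
\[
\text{(i) }P_{\nu_e}(\ph)\le P-\eps_1;\qquad\text{(ii) }e=\nu_e^u;\qquad\text{(iii) }e(\FFF_L)>1/2.
\]
The first assertion follows from Theorem \ref{t:lifts}(1). For the second, consider a sequence with $Y\to X$ and $\eps_1\to0$ for which (i) and (ii) fail. By Lemma \ref{l:rec} and ergodicity, $e$-almost every plane meets $E^s_{\nu_e}\oplus\RR Y$ nontrivially. By Theorem \ref{t:lifts}(2), the distance from this space to $E^{cs}$ tends to zero in measure, and $\liminf\nu_e(\TTT_L)>3/4$. Since $L$ is fixed, comparing \eqref{e:cs} with \eqref{e:folded} shows that (iii) eventually holds. This proves the claim.

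Shrink the neighborhood so that \eqref{e:average} holds and Lemma \ref{l:entropy}(a) applies to $\Psi$ at time $2L$. By Lemma \ref{l:lsc}, we may also assume that
\[
\|\psi-\ph\|_{C^0}+q\|J_Y\|_{C^0}<\eps_1/4,\qquad P^*:=P(Y,\psi,q)>P-\eps_1/4.
\]
Fix such a triple, and choose ergodic $\nu_i$ with $P_{\nu_i}(\psi,q)\to P^*$. For large $i$ they have $P_{\nu_i}(\ph)>P-\eps_1$, and hence $n$ positive exponents. We may assume that $\nu_i^u\to\hat\nu$. Let $\nu$ be the projection of $\hat\nu$, and let $\hat\nu=\int e\,d\tau(e)$ be its ergodic decomposition.

Given $\beta'>0$, take $r'\ge r$ and $\eps'$ from Lemma \ref{l:entropy} applied to $Y$ and $\beta'$. For $t=2jL$ put
\[
\Psi'(F)=\max\big\{\Psi_j(F)-2\beta t,\ \log\nu(B^Y_t(v_F,\eps'/2))\big\}-\log2,
\]
where $\Psi_j=\sum_{l=0}^{j-1}\Psi\circ df^Y_{2lL}$. For large $j$ we have $\Xi^Y_{r'}(\Psi',\eps',t)\le1$: the first term is controlled by Lemma \ref{l:entropy}(a), and the second by disjointness of the balls. The function $\Psi'$ is lower semicontinuous, and $\Psi'/t$ is bounded uniformly in $j$. Lemma \ref{l:entropy}(b) gives
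\[
\limsup_ih_{\nu_i}\le\beta'-\frac1t\int\Psi'\,d\hat\nu.
\]
For almost every $e$, the upper limit of $-\frac1t\int\Psi'\,de$ as $j\to\infty$ is at most $2\beta-\frac1{2L}\int\Psi\,de$, by invariance. It is also at most $h_{\nu_e}$, by the Shannon--McMillan--Breiman theorem for $\nu$ and a partition of small diameter. Using Fatou's lemma and then letting $\beta'\to0$, we obtain
\[
P^*\le\int\Big[\min\Big\{h_{\nu_e},\,2\beta-\frac1{2L}\int\Psi\,de\Big\}+\int\psi\,d\nu_e-q\int J_Y\,de\Big]\,d\tau(e).
\]
In case (iii), \eqref{e:Psi} and \eqref{e:average} bound the second entry of the minimum by $P-\int\ph\,d\nu_e+5\beta-\kappa/4$. So in cases (i) and (iii), the integrand is at most $P-3\eps_1/4<P^*$. In case (ii) it is at most $P_{\nu_e}(\psi,q)\le P^*$. Hence $P_{\nu_e}(\psi,q)=P^*$ for almost every $e$. This completes the proof of Theorem \ref{t:main}. \qed

\begin{proof}[Proof of Theorem \ref{t:metrics}]
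Rescaling the fibers identifies the unit tangent bundle of any metric with $N$. Under this identification, the geodesic vector field depends continuously on the metric in the $C^\infty$ topology. Apply Theorem \ref{t:main} with $\ph_0=\psi=0$ and $q_0=0$.
\end{proof}

\section{Examples}\label{s:examples}

\subsection{Metrics with conjugate points}
Suppose $(M,g)$ has a singular closed geodesic $\gamma$, as in the examples of Heintze and Gromov discussed in \cite{BCFT,Kn}. Let $J$ be a unit orthogonal parallel Jacobi field along it. Take a smooth $u\ge0$ that vanishes on $\gamma$ and has positive definite normal Hessian at some point of $\gamma$. For the metric $e^{-2su}g$ with $s>0$, the curve $\gamma$ is still a geodesic, $J$ is still parallel, and the curvature of the plane spanned by $\dot\gamma$ and $J$ is $s\nabla^2u(J,J)$. The index form of $\sin(\pi t/T)J(t)$ on $[0,T]$ is therefore negative for large $T$. So these metrics have conjugate points, as do all metrics near them. Theorem \ref{t:metrics} applies when $s$ is small.

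\subsection{Proof of Theorem \ref{t:sharp}}
Let $\gamma$ be the regular closed geodesic, regarded also as a periodic orbit. Let $\mu_\gamma$ be its invariant measure and $\chi=\chi^+(\mu_\gamma)>0$. Take a smooth $u\ge0$ on $N$ that vanishes exactly on this orbit, and put $\ph_0=-Ru$. As $R\to\infty$, upper semicontinuity of entropy gives
\[
P(\ph_0+q_0\ph^u)\to-q_0\chi,\qquad P(\Sing,\ph_0+q_0\ph^u)\to-\infty.
\]
So for large $R$ the gap holds, and the pressure is less than $\chi/r$ in case (1), where $q_0=0$, and negative in case (2). It suffices to find perturbations with invariant measures tending to $\mu_\gamma$, whose entropies have lower limit at least $\chi/r$ in case (1), and which are carried by sinks in case (2). We create an arc of homoclinic tangencies, and then use a construction going back to Misiurewicz \cite{Mi}; see also \cite{Bu14}.

\emph{Step one: an arc of tangencies.}
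Write the metric on the cylinder as $dx^2+dy^2$, $0\le x\le3l$, where the circle $x=0$ borders the component of the complement that contains $\gamma$. Choose a smooth $\zeta\ge0$, supported in $(0,3l)$, with $\zeta(l)=\zeta(2l)=1$, $\zeta<1$ elsewhere on $[0,2l]$, $\zeta''(l)<0$, and $\zeta'(2l)>0$. For small $s>0$, replace the metric by $dx^2+(1-s\zeta(x))^2dy^2$. The circle $x=l$, oriented by $y$, becomes a hyperbolic closed geodesic $\gamma'$. By Clairaut's relation, its stable and unstable branches on the side $x>l$ coincide. Its branches on the other side consist of the geodesics that cross $x=0$ at the angle $\arccos(1-s)$.

In the original universal cover, choose a lift $\widetilde\gamma$ of $\gamma$ in a component of the complement of the lifted cylinders, and a lift $c$ of the circle $x=0$ on the boundary of that component. The component is convex. The geodesics $\widetilde\gamma$ and $c$ have no common endpoint, since $\gamma$ is regular. The geodesic from $\widetilde\gamma(-\infty)$ to $c(t)$ meets $c$ at a positive angle. This angle is a $C^1$ function of $t$, and it tends to zero as $t\to\infty$ by the visibility property of $\widetilde M$. The same holds for the geodesic from $c(t)$ to $\widetilde\gamma(\infty)$ as $t\to-\infty$. By Sard's theorem, there are arbitrarily small $s$ for which $\arccos(1-s)$ is an attained regular value of both angle functions. For these $s$, the weak unstable and stable manifolds of $\gamma$ meet the weak stable and unstable manifolds of $\gamma'$, respectively, transversally.

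Next make a $C^\infty$-small change of the vector field near $\gamma$, keeping this orbit, so that its multipliers $0<a_s<1<a_u$ are nonresonant and $a_sa_u<1$. The transverse intersections and the homoclinic connection of $\gamma'$ persist. Fix a small flow box on that connection. By the inclination lemma, pieces of the weak unstable and stable manifolds of $\gamma$ converge in $C^\infty$ to the connection inside the box. We take the pieces whose past and future orbits, respectively, do not meet the box again. A $C^\infty$-small change in the box then makes two such pieces agree along an arc of orbits.

\emph{Step two: sinks and horseshoes.}
By Sternberg's theorem, the return map at $\gamma$ is $T_0(x,y)=(a_sx,a_uy)$ in smooth coordinates. After scaling, the transition along the arc takes $(0,1)$ to $(1,0)$, and has the form
\[
T_1(x,1+y)=(A(x,y),B(x,y)),\qquad B(0,y)=0,\quad|A|<3/2,
\]
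for $|x|,|y|\le2\rho$. Let $j$ be large and let $\omega$ be a smooth function with $|\omega|\le\rho/2$. Change the vector field in a fixed flow box along the transition, so that $B$ becomes $B+a_u^{-j}(1+\omega(y))$ on $|x|,|y|\le\rho$. For the functions $\omega$ below, this can be done with a change of $C^r$ size $O(a_u^{-j}(1+\|\omega\|_{C^r}))$. Then
\[
T_0^jT_1(x,1+y)=\big(a_s^jA(x,y),\,1+\omega(y)+a_u^jB(x,y)\big).
\]
On the rectangle $\{|x|\le2a_s^j,\ |y|\le\rho\}$ we have $a_u^jB=O((a_sa_u)^j)$, so the rectangle is mapped into its interior. The return time is $j|\gamma|+O(1)$, where $|\gamma|$ is the period. As $j\to\infty$, all invariant measures carried by the orbits of the rectangle tend to $\mu_\gamma$.

For (2), take $\omega=0$. The change tends to zero in $C^\infty$. In the coordinates $(x/a_s^j,y)$, the return map converges in $C^1$ to $(x',y)\mapsto(A(0,y),0)$, whose derivative is nilpotent. So it has an attracting fixed point for large $j$.

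For (1), take $\omega(y)=\frac\rho2\sin(K_jy)$ with $K_j=a_u^{j/r}/j$. The change tends to zero in $C^r$. The interval $|y|\le\rho/4$ contains at least $K_j/C$ disjoint closed intervals that $\omega$ maps onto $[-\rho/3,\rho/3]$. A path crossing the strip over one of them is mapped to a path crossing all these strips. Hence the return map has entropy at least $\log(K_j/C)$, and the orbits of the rectangle carry a measure of entropy at least $\log a_u/(r|\gamma|)-o(1)$.

Finally, let the perturbations of Step one tend to zero, so that $\log a_u/|\gamma|\to\chi$, and choose $j$ sufficiently large for each of them. This gives the required sequences. \qed

\end{document}
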